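\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\AG}{\mathbb A_d}
\newcommand{\Hil}{\mathfrak H}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\Rad}{\mathcal R}
\newcommand{\kr}{\mathsf c}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\HS}{\mathrm{HS}}
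\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Scars and the large deviations of Berry's random wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential cost of rare events for Berry's random wave in a
window of size $R$ in $\R^d$, $d\ge2$. For bounded local observables, including
excursion volumes and counts of nodal domains, we prove an exact variational
formula at speed $R^{d-1}$, valid for deviations of every size. It says that the
cheapest way to produce a deviation is to make straight lines brighter or darker
and to add one deterministic wave.

Near the mean, and at positive levels, the deterministic wave is absent. This
gives explicit rate functions for both tails of excursion and level set volumes,
and for the lower tails of critical point counts. The conditioned field is
locally a Gaussian wave whose intensity is carried by lines and solves a
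nonlinear X-ray equation. The second-order term of the free energy is the
covariance of the fractional Gaussian field of index $\frac12$. The third-order
term contains an interaction between crossing lines that Poisson line processes
do not have.

\smallskip
\noindent{\bf Keywords}: Random waves; scars; large deviations; X-ray transform;
nodal domains; stochastic localization.

\noindent{\bf AMS Classification}: 60G60, 60F10; 60D05, 44A12.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$, and let $\sigma$ be the uniform probability on $S^{d-1}$.
{\bf Berry's random wave} is the centered Gaussian field $B$ on $\R^d$ with
\[
\E[B(x)B(y)]=\int_{S^{d-1}}e^{i\ip{x-y}{\theta}}\,\sigma(d\theta).
\]
Its samples solve $\Delta B+B=0$. Berry \cite{Be} put it forward as the local
model for eigenfunctions of chaotic systems. In simulations it shows long,
nearly straight filaments, called {\bf scars}, which were first reported by
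O'Connor, Gehlen and Heller \cite{OGH}.

Gass, Peccati and Stecconi \cite{GPS} recently linked these patterns to the
fluctuations of geometric observables. They proved that critical point counts,
level set volumes and excursion volumes at generic levels converge, after
normalization, to the fractional Gaussian field $\mathrm{FGF}_{1/2}$. A Poisson
line process has the same limit. They also observed, through an example of
Beliaev and Hegde, that fields with no visible scars can have this limit too,
and they asked whether waves and line processes remain close in some stronger
sense. The Gaussian limit is therefore too coarse to decide whether lines play
a real role.

We address this question at the scale of large deviations. There, the known
results are bounds. Nazarov and Sodin \cite{NS} proved exponential concentration
of the nodal count of random spherical harmonics, and Priya \cite{Pr} treated
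the plane wave. For excursion volumes of random waves on manifolds, Muirhead and
Wigman \cite{MW} obtained upper and lower bounds which, at non-zero levels,
match up to constants in the exponent. Macci, Rossi and Todino \cite{MRT} proved
moderate deviation estimates for nodal lengths. Hegde \cite{He} found the
exponent of the hole probability for critical points, and asked what the
conditioned field looks like. We know of no earlier identification of a large
deviation rate function for an excursion, level set or critical point observable
of $B$.

\medskip
The results of this paper are the following.
\begin{itemize}
\item[\bf(1)] Theorem \ref{t:main} gives an exact variational formula for the
large deviations, of any size, of bounded local observables. There are two
parameters: a positive function $\rho$ on the space of lines, and a
deterministic wave $m$. The formula covers the number of nodal domains.
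\item[\bf(2)] Theorem \ref{t:explicit} solves the variational problem near the
mean for the four geometric observables of \cite{GPS}. There $m=0$, and the rate
function is the least entropy of a function $\rho$ that produces the required
value.
\item[\bf(3)] Theorem \ref{t:cond} identifies the conditioned field. The
conditioning acts on the wave only by changing its intensity along straight
lines.
\item[\bf(4)] Proposition \ref{p:taylor} makes the comparison with Poisson lines
precise. The two models have the same large deviation speed, and both have a
cubic term carried by collinear triples. For the wave there is a second cubic
term, coming from lines that cross.
\end{itemize}

\begin{remark}[Method and related work]
For quadratic functionals of Gaussian processes, large deviations follow from
Szeg\H o-type theorems \cite{BD}, and the entropy density $\rho-1-\log\rho$ is
familiar from Donsker and Varadhan \cite{DV}. For nonlinear functionals,
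Chatterjee and Dembo \cite{CD} and Eldan \cite{E1} showed that it suffices to
shift the mean when the gradient has low complexity. That hypothesis fails here,
because the gradient has a linear part of full rank, and the covariance has to
move as well.

We condition on a very noisy copy of the field. This way of decomposing a
measure at a small cost in entropy is due to Eldan \cite{E2}, and we use it in
the form given by El Alaoui and Montanari \cite{EM}. The new step is Lemma
\ref{l:key}: however strong the noise, the noisy copy determines the whole
nonlinear part of the gradient. The conditional law is then nearly Gaussian.
Lemma \ref{l:avg}, which brings in the lines, is a Hilbert--Schmidt analogue of
velocity averaging \cite{GLPS}.
\end{remark}

\begin{remark}[What is not proved]
Far from the mean we do not evaluate the supremum over $m$, and we do not show
that it converges as $R\to\infty$. Upper tails of critical point counts are not
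covered. Our line intensities are macroscopic, so they do not resolve the
individual filaments of a typical sample.
\end{remark}

\section{Statement of the results}

\subsection{Conventions}

Throughout, $N=R^{d-1}$ and $\varphi_R=\varphi(\cdot/R)$. A {\bf wave} is a real
solution of $\Delta f+f=0$ on $\R^d$. The space $\W$ of waves carries the
topology of locally uniform convergence. It is Polish, and derivatives depend
continuously on $f$. We write $\tau_xf=f(x+\cdot)$.

Let $\Hil$ be the real Hilbert space of functions $m\in L^2(\sigma;\mathbb C)$
with $m(-\theta)=\overline{m(\theta)}$, and denote its norm by $|m|$. Put
$e_x(\theta)=e^{-i\ip x\theta}$. We regard $m\in\Hil$ as the wave
$x\mapsto\ip m{e_x}$. We realize $B$ as $B(x)=W(e_x)$, with $W$ isonormal on
$\Hil$. For a finite even measure $\varrho$ on $S^{d-1}$, let $g_\varrho$ be the
centered stationary Gaussian wave with spectral measure $\varrho$. Functions on
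the sphere are identified with measures through $\sigma$.

\subsection{Scarred waves and their entropy}

Let $\AG$ be the space of unoriented affine lines, with the measure $\nu$ defined by
\[
\int a\,d\nu=\kappa\int_{S^{d-1}}\int_{\theta^\perp}a(p+\R\theta)\,dp\,\sigma(d\theta),
\qquad \kappa=\frac{|S^{d-1}|}{(2\pi)^{d-1}}.
\]
For $\psi(x,\theta)$ even in $\theta$, the {\bf X-ray transform} is
$\Rad\psi(\ell)=\int_\ell\psi(x,\theta_\ell)\,dx$, where $\theta_\ell$ is a
direction of $\ell$. By Fubini's theorem,
\begin{equation}\label{e:fubini}
\iint\psi(x,\theta)\,a(x+\R\theta)\,\sigma(d\theta)\,dx=\frac1\kappa\int a\,\Rad\psi\,d\nu .
\end{equation}

\begin{definition}
A {\bf line intensity} is a continuous function $\rho:\AG\to(0,\infty)$ equal to
$1$ outside a compact set. Its {\bf entropy} is
\[
\I(\rho)=\int\Xi(\rho)\,d\nu,\qquad \Xi(r)=\tfrac12(r-1-\log r).
\]
For $z\in\R^d$ we put $\rho_z(\theta)=\rho(z+\R\theta)$, and we call $g_{\rho_z}$
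the {\bf scarred wave} seen from $z$. The {\bf cost} of a pair $(\rho,m)$, with
$m\in\Hil$, is
\[
\I_R(\rho,m)=\I(\rho)+\frac{|m|^2}{2N}.
\]
\end{definition}

\subsection{The variational formula}

\begin{definition}
A bounded Borel function $F:\W\to\R$ is {\bf admissible} if it is almost surely
continuous at $g_\varrho+h$ whenever $\varrho$ is not singular with respect to
$\sigma$ and $h$ is an independent stationary random wave.
\end{definition}

Every bounded continuous function is admissible. For $\varphi\in L^1(\R^d)$ set
\[
X_R(F,\varphi)=\int\varphi(z)F(\tau_{Rz}B)\,dz,\qquad
M_R(F,\varphi;\rho,m)=\int\varphi(z)\,\E F(g_{\rho_z}+\tau_{Rz}m)\,dz .
\]

\begin{theorem}\label{t:main}
Let $F_1,\dots,F_k$ be admissible and let $\varphi_1,\dots,\varphi_k\in L^1(\R^d)$.
Write $X_R$ and $M_R(\rho,m)$ for the corresponding vectors in $\R^k$. For every
continuous $\Phi:\R^k\to\R$, and along every sequence $R\to\infty$,
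\begin{equation}\label{e:main}
\limsup_R\frac1N\log\E\,e^{N\Phi(X_R)}
=\sup_\rho\,\limsup_R\,\sup_{m\in\Hil}\Big\{\Phi\big(M_R(\rho,m)\big)-\I_R(\rho,m)\Big\}.
\end{equation}
\end{theorem}

\begin{corollary}\label{c:prob}
For every $a\in\R^k$, and along every sequence $R\to\infty$,
\[
\lim_{\eps\to0}\limsup_R\frac1N\log\PP(|X_R-a|<\eps)
=-\lim_{\eps\to0}\inf_\rho\liminf_R\inf_m\big\{\I_R(\rho,m):|M_R(\rho,m)-a|<\eps\big\}.
\]
\end{corollary}

To deduce the corollary, take $-K\le\Phi\le0$, equal to $0$ within distance $\eps$
of $a$ and to $-K$ beyond distance $2\eps$. Then let $K\to\infty$ and $\eps\to0$.

To count nodal domains, let $D(f)$ be the component of $\{f\ne0\}$ containing
the origin. Fix a continuous $\vartheta:[0,\infty]\to[0,1]$ equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty]$. Put
$F_L(f)=\vartheta(\operatorname{diam}D(f)/L)/\operatorname{vol}D(f)$, with
$F_L(f)=0$ if $f(0)=0$. Then $R^dX_R(F_L,\varphi)$ is a weighted count of the
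nodal domains of diameter less than $2L$.

\begin{proposition}\label{p:examples}
The functions $\mathbf 1_{\{f(0)>u\}}$ and $F_L$ are admissible. Suppose that
$d=2$, and let $\mathcal N_R$ be the number of all nodal domains of $B$ contained
in $\{|x|<R\}$. For all $\eps,K>0$ and all large $L$,
\[
\limsup_{R\to\infty}\frac1R\log\PP\big(|R^{-2}\mathcal N_R-X_R(F_L,\mathbf 1_{\{|z|<1\}})|>\eps\big)\le-K.
\]
\end{proposition}

In the plane, Corollary \ref{c:prob} therefore gives the large deviations of the
total nodal count on letting $L\to\infty$.

\subsection{Explicit rate functions}

Fix $u>0$. Following the numbering of \cite{GPS}, attach four measures to a wave $f$:
\begin{itemize}
\item[--] $\mathsf X_1(f)$ counts the critical points at which $f>u$;
\item[--] $\mathsf X_2(f)$ counts the local maxima at which $f>u$;
\item[--] $\mathsf X_3(f)$ is the surface measure on $\{f=u\}$;
\item[--] $\mathsf X_4(f)$ is the Lebesgue measure on $\{f>u\}$.
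\end{itemize}
We discard degenerate critical points and singular points of $\{f=u\}$. For $B$
there are almost surely none. Let $\mathsf X$ be one of these measures. Let
$\varphi\ge0$ be either a non-zero continuous function with compact support or
the indicator of a ball, and put
\[
Y_R=R^{-d}\int\varphi_R\,d\mathsf X(B).
\]

For a positive continuous even function $\varrho$ on the sphere, let $\kr(\varrho)$
be the mean density of $\mathsf X(g_\varrho)$, which is given by the Kac--Rice
formula. Let $\kr'(\varrho;\theta)$ be its first variation, that is, the even
function such that
$\frac{d}{dr}\kr(\varrho+r\omega)|_{r=0}=\int\kr'(\varrho;\cdot)\,\omega\,d\sigma$
for even $\omega$. Set $a_0=\kr(1)\int\varphi=\E Y_R$.

\begin{theorem}\label{t:explicit}
There is $t_0>0$ with the following properties.
\begin{itemize}
\item[\bf(a)] For $|t|<t_0$, the equation
\begin{equation}\label{e:EL}
\frac1{\rho(\ell)}=1-\frac{2t}\kappa\int_\ell\varphi(z)\,\kr'(\rho_z;\theta_\ell)\,dz,
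\qquad \ell\in\AG,
\end{equation}
has a unique solution $\rho^t$ uniformly close to $1$. The function
\[
\Lambda(t)=t\int\varphi(z)\,\kr(\rho^t_z)\,dz-\I(\rho^t)
\]
is real-analytic, with $\Lambda'(0)=a_0$ and $\Lambda''>0$.
\item[\bf(b)] For $-t_0<t<0$ one has $N^{-1}\log\E e^{tNY_R}\to\Lambda(t)$.
Moreover, with $a=\Lambda'(t)$,
\[
\lim_{R\to\infty}\frac1{R^{d-1}}\log\PP(Y_R\le a)
=-\min\Big\{\I(\rho):\int\varphi(z)\,\kr(\rho_z)\,dz=a\Big\},
\]
and $\rho^t$ is the only minimizer.
\item[\bf(c)] For $\mathsf X_3$ and $\mathsf X_4$, statement {\bf(b)} also holds
for $0<t<t_0$, with the event $\{Y_R\ge a\}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:cond}
Condition $B$ on the event in Theorem \ref{t:explicit}-{\bf(b)} or {\bf(c)}. Then,
for every bounded continuous $G:\W\to\R$ and every $\psi\in C_c(\R^d)$,
\[
\int\psi(z)\,G(\tau_{Rz}B)\,dz\longrightarrow\int\psi(z)\,\E G(g_{\rho^t_z})\,dz
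\]
in conditional probability. The conditional probability of any fixed error is
exponentially small in $N$.
\end{theorem}

\begin{example}
For the excursion volume, let $p(v)=\PP(\sqrt v\,B(0)>u)$. Then \eqref{e:EL} reads
\[
\frac1{\rho(\ell)}=1-\frac{2t}\kappa\int_\ell\varphi(z)\,p'(v(z))\,dz,\qquad
v(z)=\int\rho(z+\R\theta)\,\sigma(d\theta).
\]
The variance of the conditioned wave near $Rz$ is thus the average intensity of
the lines through $z$.
\end{example}

\subsection{Comparison with Poisson lines}

By isotropy, $\kr'(1;\theta)$ is a constant $\kr_1$.

\begin{proposition}\label{p:taylor}
For each of the four observables,
\[
\Lambda''(0)=\frac{2\kr_1^2}{\kappa^2}\int(\Rad\varphi)^2d\nu
=\frac{4(2\pi)^{d-1}\kr_1^2}{|S^{d-1}|^2}\iint\frac{\varphi(x)\varphi(y)}{|x-y|^{d-1}}\,dx\,dy .
\]
For $\mathsf X_4$, with $\dot\rho=2\kappa^{-1}p'(1)\Rad\varphi$,
\begin{equation}\label{e:third}
\Lambda'''(0)=\int\dot\rho^{\,3}\,d\nu
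+3p''(1)\int\varphi(z)\Big(\int\dot\rho(z+\R\theta)\,\sigma(d\theta)\Big)^2dz .
\end{equation}
If $u\ne\sqrt3$, no stationary Poisson line field has the same limiting free
energy as $\mathsf X_4$ for all $\varphi$ and all small $t$. This remains true if
the lines carry bounded independent weights and a homogeneous Poisson point
noise is added or subtracted.
\end{proposition}

The first formula is the $\mathrm{FGF}_{1/2}$ covariance of \cite{GPS}. The
last result shows that the wave $m$ cannot be removed from Theorem \ref{t:main}.

\begin{proposition}\label{p:coherent}
For $\mathsf X_4$ there are $a>\frac12\int\varphi$ and $C$ such that
$\PP(Y_R\ge a)\ge e^{-CN}$ for large $R$. On the other hand,
$\int\varphi\,\kr(\rho_z)\,dz<\frac12\int\varphi$ for every line intensity $\rho$.
\end{proposition}

\section{Preliminary notions}

\subsection{Energy bounds}

We fix a ball $\mathcal B\subset\R^d$ centered at the origin, containing the unit
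neighborhood of the supports of the test functions in use. Constants may depend
on it. The trace inequality \cite[Theorem 7.1.26]{Ho} states that, for $r\ge1$,
\begin{equation}\label{e:trace}
\int_{|x-x_0|\le r}|\ip m{e_x}|^2dx\le Cr|m|^2,\qquad m\in L^2(\sigma;\mathbb C),\ x_0\in\R^d.
\end{equation}
For $f\in\W$ put $\|f\|_*^2=\int f(x)^2e^{-|x|}dx\in[0,\infty]$. By elliptic
regularity and Fatou's lemma, the sets $\{\|f\|_*\le M\}$ are compact in $\W$.
Hence the law of $g_\varrho$ is weakly continuous in $\varrho$.

The Gaussian quadratic form $Q=N\int_{\mathcal B}\|\tau_{Rz}B\|_*^2dz$ has mean
$CN$. By \eqref{e:trace}, its eigenvalues are bounded uniformly in $R$. Therefore
\begin{equation}\label{e:Q}
\E e^{cQ}\le e^{CN}.
\end{equation}
In the same way, \eqref{e:trace}, \eqref{e:fubini} and the bound $r\le C(1+\Xi(r))$ give
\begin{equation}\label{e:energy}
\int_{\mathcal B}\|\tau_{Rz}m\|_*^2dz\le\frac{C|m|^2}N,\qquad
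\int_{\mathcal B}\E\|g_{\rho_z}\|_*^2dz\le C(1+\I(\rho)).
\end{equation}

\subsection{Gaussian measures}

Let $\gamma$ be a standard Gaussian measure, and write $\KL$ for relative
entropy. The Gibbs variational principle says that
\begin{equation}\label{e:gibbs}
\log\int e^Hd\gamma\ \ge\ \mathcal F(\mu):=\int H\,d\mu-\KL(\mu|\gamma),
\end{equation}
with equality when $\mu$ is proportional to $e^H\gamma$. A Gaussian measure $\mu$
with mean $m$ and covariance $\mathsf C$ has
$\KL(\mu|\gamma)=\frac12|m|^2+\tr\Xi(\mathsf C)$. If $\mathsf C\le\lambda$ on
$\R^n$, the logarithmic Sobolev and Talagrand inequalities
\cite[Chapters 5 and 9]{BGL} combine to give
\begin{equation}\label{e:WI}
W_2(\mu',\mu)^2\le\lambda^2\int\Big|\nabla\log\frac{d\mu'}{d\mu}\Big|^2d\mu',
\end{equation}
where $W_2$ is the quadratic Wasserstein distance.

\subsection{Operators attached to functions of lines}

We use the semiclassical calculus on $S^{d-1}$ with parameter $1/R$; see
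\cite[Chapters 4 and 14]{Zw}. The covector $(\theta,-p)$ is identified with the
oriented line $p+\R\theta$. To a real $a\in C_c^\infty(\AG)$ the calculus
associates an operator $\Op(a)$. After averaging it with its adjoint, and with
its conjugate by $m\mapsto\overline{m(-\cdot)}$, we may assume that it is
self-adjoint and preserves $\Hil$. Neither operation changes the principal
symbol. The following standard facts hold uniformly for $a$ in bounded subsets
of $C_c^\infty$.
\begin{itemize}
\item[(S1)] $\|\Op(a)\|=O(1)$, and $\tr\Op(a)^j=N\int a^jd\nu+o(N)$ for $j\ge1$.
\item[(S2)] For smooth $b$ and bounded $z$,
$\Op(a)(b\,e_{Rz})=a(z+\R\theta)\,b\,e_{Rz}+o(1)$ in $L^2(\sigma)$.
\item[(S3)] The kernel of $\Op(a)$ with respect to $\sigma$ is $O(R^{-\infty})$
away from the diagonal. Near the diagonal it equals
\[
\kappa N\int_{\theta^\perp}a(p+\R\theta)\,e^{-iR\ip p{\theta-\theta'}}dp
+O\big(R^{d-2}(1+R|\theta-\theta'|)^{-2d}\big).
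\]
\end{itemize}
Let $a_R$ stay in a bounded subset of $C_c^\infty(\AG)$. We say that
self-adjoint operators $A_R$ on $\Hil$ {\bf have symbol} $a_R$ if
$\|A_R-\Op(a_R)\|\to0$ and $\|A_R-\Op(a_R)\|_\HS^2=o(N)$.

\begin{lemma}\label{l:symbol}
Suppose that $A_R$ has symbol $a_R$, and let $\Gamma:\R\to\R$ be continuous.
\begin{itemize}
\item[(i)] For smooth $b,b'\in\Hil$, uniformly for bounded $z$,
\[
\ip{\Gamma(A_R)(b\,e_{Rz})}{b'e_{Rz}}=\int\Gamma\big(a_R(z+\R\theta)\big)\,b\,\overline{b'}\,d\sigma+o(1).
\]
\item[(ii)] If $\Gamma(r)/r^2$ extends continuously to $r=0$, then
$\tr\Gamma(A_R)=N\int\Gamma(a_R)\,d\nu+o(N)$.
\end{itemize}
\end{lemma}

\begin{proof}
For polynomials, (i) follows from (S2). Statement (ii) follows from (S1), since
$\|A_R\|_\HS^2=O(N)$ and hence $\tr A_R^j=\tr\Op(a_R)^j+o(N)$ for $j\ge2$. In
general, approximate $\Gamma$, respectively $\Gamma(r)/r^2$, uniformly by
polynomials on an interval containing the spectra and the ranges of the symbols.
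\end{proof}

Fix a smooth $b\in\Hil$, and put $w_x=b\,e_x$ and $K(x)=\ip{w_x}{w_0}$. By
stationary phase, $|K(x)|\le C(1+|x|)^{-(d-1)/2}$. For a bounded function $v$
supported in $R\mathcal B$, define
\[
S[v]=\frac1R\int v(x)\,w_x\,dx,\qquad T[v]=\frac1R\int v(x)\,w_x\otimes w_x\,dx .
\]
From \eqref{e:trace}, its dual, and the decay of $K$ we get
\begin{equation}\label{e:ST}
|S[v]|^2\le CN\|v\|_\infty^2,\qquad \|T[v]\|\le C\|v\|_\infty,\qquad
\|T[v]\|_\HS^2\le CN\|v\|_\infty^2 .
\end{equation}

\begin{lemma}\label{l:xray}
If $\psi$ stays in a bounded subset of $C_c^\infty(\mathcal B)$, then $T[\psi_R]$
has symbol $\kappa^{-1}|b(\theta_\ell)|^2\,\Rad\psi(\ell)$.
\end{lemma}

\begin{proof}
The kernel of $T[\psi_R]$ is
$Nb(\theta)\overline{b(\theta')}\,\widehat\psi(R(\theta-\theta'))$, where
$\widehat\psi(\xi)=\int\psi(x)e^{-i\ip x\xi}dx$. The component of
$\theta-\theta'$ along $\theta$ is $O(|\theta-\theta'|^2)$. For $\xi\perp\theta$
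one has $\widehat\psi(\xi)=\int_{\theta^\perp}\Rad\psi(p+\R\theta)e^{-i\ip p\xi}dp$.
The kernel thus has the form (S3). The remainder has operator norm $O(1/R)$ by
Schur's test, and its squared Hilbert--Schmidt norm is $O(N/R^2)$.
\end{proof}

\section{Proof of the variational formula}

In Sections \ref{ss:anc}--\ref{ss:lower} we assume that $\Phi$ and the $\varphi_i$
are smooth with compact support, and that each $F_i$ has the form
\begin{equation}\label{e:trig}
F(f)=\cos\Big(\alpha+\sum_{j=1}^lk_jf(x_j)\Big).
\end{equation}
With $b=\sum_jk_je_{x_j}$, this means that $F(\tau_xy)=\cos(\alpha+\ip y{w_x})$ for
$y\in\Hil$. We write $w_{i,x}$, $K_i$, $S_i$, $T_i$ for the objects attached to $F_i$.

Let $\Hil_R\subset\Hil$ be the space of spherical polynomials of degree at most
$C_0R$. Its dimension $n$ is $O(N)$. If $C_0$ is large, Taylor's formula for the
exponential shows that $w_{i,x}$ is within $O(e^{-R})$ of $\Hil_R$ for
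$x\in R\mathcal B$. Replacing $W$ by its projection on $\Hil_R$ therefore changes
$X_R$ by $o(1)$, outside an event of doubly exponentially small probability. From
now on we work in $\Hil_R$, with its standard Gaussian measure $\gamma$. We omit
the projections of the vectors $w_{i,x}$ from the notation, since they cause only
exponentially small errors.

For $y\in\Hil_R$ put $\phi_i(x)=\alpha_i+\ip y{w_{i,x}}$ and
\[
U_i(y)=\frac1R\int\varphi_{i,R}(x)\cos\phi_i(x)\,dx,\qquad H(y)=N\Phi\big(U(y)/N\big).
\]
We have to estimate $\int e^Hd\gamma$. Note that
\[
\nabla U_i=-S_i[\varphi_{i,R}\sin\phi_i],\qquad \nabla^2U_i=-T_i[\varphi_{i,R}\cos\phi_i].
\]
By \eqref{e:ST}, $|H|\le CN$ and $|\nabla H|^2+\sum_i|\nabla U_i|^2\le CN$.

\subsection{Two ancillary lemmas}\label{ss:anc}

Let $\eta$ be a smooth probability density supported in the unit ball, and let
$\eta^r=r^{-d}\eta(\cdot/r)$. The first lemma says that, in Hilbert--Schmidt
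norm, $T[v]$ depends only on the macroscopic part of $v$.

\begin{lemma}\label{l:avg}
Let $0<\delta<1$. Uniformly over $|v|\le1$ supported in $R\mathcal B$,
\[
\|T[v-v*\eta^{\delta R}]\|_\HS^2\le C\delta N+o(N).
\]
\end{lemma}

\begin{proof}
Since $K$ is the Fourier transform of $|b|^2\sigma$, the left side is at most
\[
\frac C{R^2}\int|\widehat v(\xi)|^2\,|1-\widehat\eta(\delta R\xi)|^2\,(\sigma*\sigma)(d\xi).
\]
The measure $\sigma*\sigma$ has density $c_d|\xi|^{-1}(4-|\xi|^2)^{(d-3)/2}$ on
$|\xi|<2$. Also $|1-\widehat\eta(\delta R\xi)|^2\le C\delta R|\xi|$. By Plancherel's
theorem, the region where the density is $O(1/|\xi|)$ contributes at most
$CR^{-2}\delta R\|v\|_2^2\le C\delta N$.

It remains to treat $d=2$ and $1<|\xi|<2$. The dual of \eqref{e:trace}, after
rescaling, gives $\int_{|\xi|=r}|\widehat v|^2\le CR\|v\|_2^2$ for $1\le r\le2$.
Use this bound when $2-r<1/R$, and Plancherel's theorem otherwise. The
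contribution is at most $CR^{-2}R^{1/2}\|v\|_2^2=o(N)$.
\end{proof}

The second lemma says that $\nabla H$ is nearly affine once a noisy copy of its
argument is known. Below, $C_s$ denotes a constant that may depend on $s$ but not
on $\delta$, while $C$ depends on neither. The terms $o(N)$ are for fixed $s$ and
$\delta$.

\begin{lemma}\label{l:key}
Fix $s\ge1$ and $0<\delta<1$. There are measurable maps $Y\mapsto\beta(Y)\in\Hil_R$ and
\begin{equation}\label{e:A}
Y\mapsto A(Y)=\sum_{i=1}^kT_i[\psi^Y_{i,R}]
\end{equation}
with the following properties. The functions $\psi_i^Y$ satisfy
$\|\psi_i^Y\|_\infty\le C_s$ and lie in a bounded subset of $C_c^\infty(\mathcal B)$
that does not depend on $R$. If $Y=y+\sqrt sZ$ with $Z\sim\gamma$, then, uniformly
in $y\in\Hil_R$,
\begin{align}
\E\|\nabla^2H(y)-A(Y)\|_\HS^2&\le C\delta N+o(N),\label{e:key1}\\
\E|\nabla H(y)-A(Y)y-\beta(Y)|^2&\le C_s\delta N+o(N).\label{e:key2}
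\end{align}
\end{lemma}

\begin{proof}
Put $Z_i(x)=\ip Z{w_{i,x}}$ and $\lambda_i=e^{sK_i(0)/2}$. The phase
$\tilde\phi_i=\phi_i+\sqrt sZ_i$ is a function of $Y$. Expanding in Hermite
polynomials of $Z_i(x)$, we find
\[
\lambda_i\cos\tilde\phi_i=\cos\phi_i+E_i,\qquad
\lambda_i\sin\tilde\phi_i=\sin\phi_i+\sqrt s\,Z_i\cos\phi_i+E_i',
\]
where $E_i(x)$ has Hermite rank at least one and $E_i'(x)$ has Hermite rank at
least two. Consequently, uniformly in $y$,
\[
|\E E_i(x)E_i(x')|\le C_s|K_i(x-x')|,\qquad |\E E_i'(x)E_i'(x')|\le C_sK_i(x-x')^2 .
\]

\emph{The Hessian.} Define
\begin{align*}
c_i&=\partial_i\Phi(U(y)/N),&
\psi_i&=-c_i\,\eta^\delta*\big(\varphi_i\cos\phi_i(R\,\cdot)\big),\\
c_i^Y&=\partial_i\Phi\big((\lambda_jU_j(Y)/N)_j\big),&
\psi_i^Y&=-c_i^Y\,\eta^\delta*\big(\varphi_i\lambda_i\cos\tilde\phi_i(R\,\cdot)\big).
\end{align*}
Since $K_i$ vanishes at infinity, macroscopic averages of $E_i$ tend to zero in
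$L^2(\PP)$. Thus $c_i^Y-c_i\to0$ and $\psi_i^Y(z)-\psi_i(z)\to0$ in probability.
By equicontinuity, $\|\psi_i^Y-\psi_i\|_\infty\to0$ in probability. These
quantities are bounded, so they also tend to zero in every $L^p(\PP)$, $p<\infty$.

Put $A^\circ=\sum_iT_i[\psi_{i,R}]$ and $D=\sum_ic_i\nabla^2U_i(y)$. Neither depends
on $Z$. Lemma \ref{l:avg} gives $\|D-A^\circ\|_\HS^2\le C\delta N+o(N)$. By
\eqref{e:ST},
\[
\E\|A(Y)-A^\circ\|_\HS^2=o(N),\qquad \E|(A(Y)-A^\circ)Z|^2=o(N).
\]
Finally, $\nabla^2H-D=N^{-1}\sum_{i,j}\partial_{ij}\Phi\,\nabla U_i\otimes\nabla U_j$
has bounded Hilbert--Schmidt norm. This proves \eqref{e:key1}.

\emph{The gradient.} The expansion of the sine gives
\[
\lambda_i\nabla U_i(Y)=\nabla U_i(y)+\sqrt s\,\nabla^2U_i(y)Z-S_i[\varphi_{i,R}E_i'].
\]
The last term is negligible, because
\[
\E|S_i[\varphi_{i,R}E_i']|^2\le C_sR^{d-2}\int_{|x|\le CR}|K_i(x)|^3dx=o(N).
\]
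Multiply by $c_i$, sum over $i$, and replace $c_i$ by $c_i^Y$ on the left side.
With $V(Y)=\sum_ic_i^Y\lambda_i\nabla U_i(Y)$, we get
\[
\E|\nabla H(y)-V(Y)+\sqrt s\,DZ|^2=o(N).
\]
Now $\E|(D-A^\circ)Z|^2=\|D-A^\circ\|_\HS^2$. So we may replace $\sqrt s\,DZ$ by
$\sqrt s\,A(Y)Z=A(Y)(Y-y)$, at the price of a mean square error
$C_s\delta N+o(N)$. This is \eqref{e:key2}, with $\beta(Y)=V(Y)-A(Y)Y$.
\end{proof}

\subsection{The upper bound}\label{ss:upper}

Let $y$ have the law $\pi$ proportional to $e^H\gamma$. Let $Y=y+\sqrt sZ$ with
$Z\sim\gamma$ independent of $y$, and let $\pi_Y$ be the law of $y$ given $Y$. The
density of $\pi_Y$ is proportional to $e^{-\mathcal V}$, where
\[
\mathcal V(y)=\frac{|y|^2}2+\frac{|Y-y|^2}{2s}-H(y).
\]

\emph{Step 1: conditioning costs little.} Since $\KL(\pi|\gamma)\le2\sup|H|\le CN$,
inequality \eqref{e:gibbs} applied to $|y|^2/4$ gives $\E|y|^2\le CN$. The mutual
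information of $y$ and $Y$ equals $\E\KL(\pi_Y|\gamma)-\KL(\pi|\gamma)$. It is at
most $\E\KL(\mathcal N(y,s)|\mathcal N(0,s))=\E|y|^2/(2s)$. Therefore
\begin{equation}\label{e:step1}
\log\int e^Hd\gamma=\mathcal F(\pi)\le\E\,\mathcal F(\pi_Y)+CN/s .
\end{equation}

\emph{Step 2: there are few unstable directions.} Write $A=A(Y)$, and let
$P=(A-1-\frac1{2s})_+$ be the positive part. We claim that
\begin{equation}\label{e:step2}
\E|PZ|^2\le C\delta N+o(N).
\end{equation}
Take a second observation $Y'$ of $y$, with noise variance $2s$. Let $\mathcal V'$
and $A'$ be the corresponding objects, and put $P'=(A'-1-\frac1{2s})_+$.
Integration by parts shows that
\[
\E\big[1+\tfrac1{2s}-\nabla^2H(y)\,\big|\,Y'\big]
=\E[\nabla^2\mathcal V'\,|\,Y']=\E[\nabla\mathcal V'\otimes\nabla\mathcal V'\,|\,Y']\ge0 .
\]
Taking the trace against $P'$, we obtain
$\|P'\|_\HS^2\le\tr\big(P'\,\E[A'-\nabla^2H(y)\,|\,Y']\big)$. The positive part is
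a contraction for the Hilbert--Schmidt norm, so $\|P-P'\|_\HS\le\|A-A'\|_\HS$.
Applying \eqref{e:key1} to both observations, we get
$\E\|P\|_\HS^2\le C\delta N+o(N)$.

The operator $P$ depends on $Z$. However, by \eqref{e:A}, \eqref{e:ST} and the
Arzel\`a--Ascoli theorem, its possible values have an $\eps$-net for the operator
norm whose size does not depend on $R$. For each fixed value $P_0$, the variable
$|P_0Z|^2$ has mean $\|P_0\|_\HS^2$ and variance $O(N)$. Hence
$\E\sup_{P_0}\big||P_0Z|^2-\|P_0\|_\HS^2\big|=o(N)$, and \eqref{e:step2} follows.

\emph{Step 3: the conditional law is nearly Gaussian.} Put
\[
J=1+\tfrac1s-A+P=\max\big(1+\tfrac1s-A,\tfrac1{2s}\big),\qquad
m=J^{-1}\big(PY+Y/s+\beta(Y)\big).
\]
Both are functions of $Y$, and $\frac1{2s}\le J\le C_s$. Let $\gamma_Y$ be the
Gaussian measure with mean $m$ and covariance $J^{-1}$. Using $Y-y=\sqrt sZ$, we find
\[
\nabla\mathcal V(y)-J(y-m)=\sqrt s\,PZ-\big(\nabla H(y)-Ay-\beta(Y)\big).
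\]
The left side is $-\nabla\log(d\pi_Y/d\gamma_Y)$. By \eqref{e:WI}, \eqref{e:key2}
and \eqref{e:step2},
\begin{equation}\label{e:W2}
\E\,W_2(\pi_Y,\gamma_Y)^2\le C_s\delta N+o(N).
\end{equation}

Let $\mathcal L=H-\log(d\gamma_Y/d\gamma)$. Then
\[
\mathcal F(\gamma_Y)=\int\mathcal L\,d\gamma_Y,\qquad
\mathcal F(\pi_Y)=\int\mathcal L\,d\pi_Y-\KL(\pi_Y|\gamma_Y)\le\int\mathcal L\,d\pi_Y .
\]
Given $Y$, couple $y\sim\pi_Y$ and $y'\sim\gamma_Y$ optimally. On the segment
$[y,y']$, the gradient $\nabla\mathcal L(\zeta)=\nabla H(\zeta)+J(\zeta-m)-\zeta$
has norm at most $C_s(\sqrt N+|y|+|y'-m|+|y-y'|)$. Since $\E|y'-m|^2\le2sn$, the
Cauchy--Schwarz inequality and \eqref{e:W2} give
$\E\mathcal F(\pi_Y)\le\E\mathcal F(\gamma_Y)+C_s\sqrt\delta N+o(N)$. Together with
\eqref{e:step1}, this shows that for each $R$ some value of $Y$ satisfies
\begin{equation}\label{e:step3}
\log\int e^Hd\gamma\le\mathcal F(\gamma_Y)+\big(C/s+C_s\sqrt\delta+o(1)\big)N .
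\end{equation}

\emph{Step 4: the Gaussian measure is a scarred wave.} Fix such a value. By Lemma
\ref{l:xray}, $A$ has a symbol $a_R$ supported in the interior of the compact set
$\mathcal K$ of lines meeting $\overline{\mathcal B}$. We have $J^{-1}=\Gamma(A)$,
where $\Gamma(r)=1/\max(1+\frac1s-r,\frac1{2s})$. Define a line intensity
$\rho^{(R)}$ to be $\Gamma(a_R)$ on $\mathcal K$. Outside $\mathcal K$, let it
interpolate between $\Gamma(0)=s/(s+1)$ and $1$ within a fixed compact set.

The function $(\Xi\circ\Gamma-2\,\Xi(\Gamma(0)))_+$ vanishes near $0$, and
$\Xi(\Gamma(0))\le C/s^2$. Lemma \ref{l:symbol}(ii), applied to this function, gives
\[
\KL(\gamma_Y|\gamma)=\tfrac12|m|^2+\tr\Xi(\Gamma(A))\ge N\big(\I_R(\rho^{(R)},m)-C/s^2-o(1)\big).
\]
Next, by Lemma \ref{l:symbol}(i), uniformly in $m$,
\begin{equation}\label{e:mean}
\begin{aligned}
\frac1N\int U_i\,d\gamma_Y
&=\int\varphi_i(z)\cos\big(\alpha_i+\ip m{w_{i,Rz}}\big)\,e^{-\frac12\ip{\Gamma(A)w_{i,Rz}}{w_{i,Rz}}}dz\\
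&=M_R(F_i,\varphi_i;\rho^{(R)},m)+o(1).
\end{aligned}
\end{equation}
The Gaussian Poincar\'e inequality bounds the variance of $U_i/N$ by $C_s/N$. Hence
\[
\frac1N\mathcal F(\gamma_Y)\le\Phi\big(M_R(\rho^{(R)},m)\big)-\I_R(\rho^{(R)},m)+C/s^2+o(1).
\]
Pass to a subsequence that attains the left side of \eqref{e:main}, and then to a
further one along which $\rho^{(R)}$ converges uniformly to a line intensity
$\rho$. Replacing $\rho^{(R)}$ by $\rho$ changes the last bound by $o(1)$. Insert it
in \eqref{e:step3}, let $\delta\to0$, and then let $s\to\infty$. This proves the
inequality $\le$ in \eqref{e:main}.

\subsection{The lower bound}\label{ss:lower}

By uniform approximation we may assume that $\rho$ is smooth. For $m\in\Hil$, let
$\mu$ be the Gaussian law for $W$ with mean $m$ and covariance
$\exp\Op(\log\rho)$. Lemma \ref{l:symbol}(ii), with $\Gamma(r)=\Xi(e^r)$, shows that
its relative entropy is $N\I_R(\rho,m)+o(N)$. As in \eqref{e:mean}, under $\mu$ the
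vector $X_R$ has mean $M_R(\rho,m)+o(1)$ and variance $o(1)$. These errors are
uniform in $m$. The inequality $\ge$ in \eqref{e:main} now follows from
\eqref{e:gibbs}.

\subsection{General observables}

Since the $F_i$ are bounded, both sides of \eqref{e:main} are continuous under
$L^1$ approximation of the $\varphi_i$ and locally uniform approximation of $\Phi$.
So we may keep our assumptions on $\varphi_i$ and $\Phi$. Linear combinations of
observables can be absorbed into $\Phi$. Hence \eqref{e:main} holds for
{\bf trigonometric polynomials}, meaning finite linear combinations of the
functions \eqref{e:trig}.

As $\Phi$ is bounded, events of probability $e^{-KN}$ and pairs of cost above $K$
do not affect \eqref{e:main} when $K$ is large. It is therefore enough, given $K$
and $\eps$, to approximate each $F=F_i$ by a function $F'$ from a class for which
\eqref{e:main} is known, with $\|F'\|_\infty\le\|F\|_\infty$ and
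\begin{gather}
\limsup_R\frac1N\log\PP\big(X_R(|F-F'|,\mathbf 1_{\mathcal B})>\eps\big)\le-K,\label{e:ap1}\\
\sup_\rho\limsup_R\sup_{m:\ \I_R(\rho,m)\le K}M_R(|F-F'|,\mathbf 1_{\mathcal B};\rho,m)\le\eps.\label{e:ap2}
\end{gather}

\emph{Continuous $F$.} On the compact set $\{\|f\|_*\le M\}$, the
Stone--Weierstrass theorem approximates $F$ by a continuous function of finitely
many values of $f$. Truncate this function at $\|F\|_\infty$, make it periodic
outside a large cube, and take a Fej\'er mean. For any $\eps'>0$, this produces a
trigonometric polynomial $F'$ with $|F-F'|\le\eps'+2\|F\|_\infty\|f\|_*^2/M^2$. For
$M$ large and $\eps'$ small, \eqref{e:Q} gives \eqref{e:ap1} and \eqref{e:energy}
gives \eqref{e:ap2}.

\emph{Admissible $F$.} Choose continuous functions $F_j^-\le F\le F_j^+$, bounded by
$\|F\|_\infty$, that converge monotonically to the semicontinuous envelopes of $F$.
Then $D_j=F_j^+-F_j^-$ decreases, and it tends to zero at the continuity points of
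$F$. We claim that \eqref{e:ap2} holds for large $j$ with $D_j$ in place of $|F-F'|$.

Suppose not. Then for each $j$ there are a line intensity $\rho^j$, an arbitrarily
large $R_j$, and a vector $m_j$, with cost at most $K$ and
$M_{R_j}(D_j,\mathbf 1_{\mathcal B};\rho^j,m_j)>\eps$. Let $z$ be uniform in
$\mathcal B$, and consider the random pair
\[
(\varrho_j,h_j)=(\rho^j_z\,\sigma,\ \tau_{R_jz}m_j).
\]
By \eqref{e:energy} these pairs are tight. Let $(\varrho,h)$ be a subsequential
limit in law. We choose $R_j\ge j^2$ so large that translating lines by at most
$j/R_j$ changes $\rho^j$ by at most $1/j$. Then $(\varrho,\tau_xh)$ has the law of
$(\varrho,h)$ for every $x$. So $h$ is stationary given $\varrho$.

Consider the functional
\[
\mathcal J(\varrho)=\sup\Big\{\int\log(1+\omega)\,d\sigma-\int\omega\,d\varrho:\ \omega\in C(S^{d-1}),\ \omega\ge0\Big\}.
\]
It is non-negative and lower semicontinuous, and it is infinite on singular
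measures. The inequality $\log(1+\omega)-\omega r\le2\,\Xi(r)$ and \eqref{e:fubini}
give $\E\mathcal J(\varrho_j)\le CK$. So $\varrho$ is almost surely not singular.
By admissibility, $\E D_i(g_\varrho+h)\to0$ as $i\to\infty$. But $D_i\ge D_j$ for
$j\ge i$, so weak convergence gives
$\E D_i(g_\varrho+h)\ge\eps/\operatorname{vol}\mathcal B$ for every $i$. This
contradiction proves the claim.

Take $j$ such that the claim holds with $\eps/2$. Apply \eqref{e:main} to the
continuous function $D_j$, with $\Phi\le0$ equal to $-K$ on $(-\infty,3\eps/4]$ and to
$0$ on $[\eps,\infty)$. The right side is at most $-K$. This gives \eqref{e:ap1} with
$D_j$ in place of $|F-F'|$. Thus $F'=F_j^+$ has the required properties, and Theorem
\ref{t:main} is proved. \qed

\section{Geometric observables: proofs of Theorems \ref{t:explicit} and \ref{t:cond}}

\subsection{Kac--Rice densities and the X-ray equation}

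Let $\mathrm jf=(f(0),\nabla f(0),\nabla^2f(0))$, which takes values in the
finite-dimensional space $\mathrm j\W$. Let $\Sigma(\varrho)$ be the covariance of
$\mathrm jg_\varrho$. It is linear and weakly continuous in $\varrho$, and one of its
entries is the total mass of $\varrho$. It is positive definite when $\varrho$ has a
positive density. Put $\Sigma_0=\Sigma(\sigma)$.

Let $f$ be a Gaussian wave, not necessarily centered or stationary, whose jets
are non-degenerate in an open set. By the Kac--Rice formula \cite[Chapter 6]{AW},
the mean of $\mathsf X(f)$ has density $\kr(\Sigma,v)$ at each point $x$ of that set,
where $\Sigma$ and $v$ are the covariance and the mean of $\mathrm j\tau_xf$. In each
of the four cases, $\kr(\Sigma,v)$ is the integral of the $\mathcal N(v,\Sigma)$
density against a fixed measure of polynomial growth on $\mathrm j\W$. It is
therefore real-analytic for $\Sigma>0$. In this notation,
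$\kr(\varrho)=\kr(\Sigma(\varrho),0)$.

Multiplying $\varrho$ by $r$ has the same effect as dividing $u$ by $\sqrt r$. Hence
$\kr_1=-\frac u2\partial_u\kr(1)$. This is positive in all four cases. For
$\mathsf X_3$, the density $\kr(1)$ is a multiple of $e^{-u^2/2}$. For $\mathsf X_4$,
it is a Gaussian tail. For $\mathsf X_1$ and $\mathsf X_2$, the heights of local
maxima have a positive density at $u>0$, because the Hessian is negative definite
with positive probability given $B(0)=u$ and $\nabla B(0)=0$.

Apply the analytic implicit function theorem in $C(\mathcal K)$, where $\mathcal K$
is again the set of lines meeting $\overline{\mathcal B}$. It gives the solution
$\rho^t$ of \eqref{e:EL}, with
\[
\rho^t=1+t\dot\rho+O(t^2),\qquad \dot\rho=2\kappa^{-1}\kr_1\Rad\varphi .
\]
By \eqref{e:fubini}, equation \eqref{e:EL} says that $\rho^t$ is a critical point of
$t\int\varphi\,\kr(\rho_z)\,dz-\I(\rho)$. Therefore
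\begin{equation}\label{e:deriv}
\Lambda'(t)=\int\varphi\,\kr(\rho_z^t)\,dz,\qquad
\Lambda''(0)=\frac{2\kr_1^2}{\kappa^2}\int(\Rad\varphi)^2d\nu>0 .
\end{equation}
This proves Theorem \ref{t:explicit}-{\bf(a)}.

\subsection{Reduction to continuous observables}

Let $\epsilon$ be the sign of $t$, so that $\epsilon=+1$ occurs only for
$\mathsf X_3$ and $\mathsf X_4$. With $\eta$ as in Section \ref{ss:anc}, put
$F(f)=\int\eta\,d\mathsf X(f)$. Let $q(r)=r^2/(1+r)$, which is convex and increasing
on $[0,\infty)$. For $\Sigma_*>0$ define the tangent approximation
\[
\mathsf T_{\Sigma_*}(\varrho,h)=\kr(\Sigma_*,0)+\ip{\partial_\Sigma\kr(\Sigma_*,0)}{\Sigma(\varrho)-\Sigma_*}
+\int\eta(x)\,\ip{\partial_v\kr(\Sigma_*,0)}{\mathrm j\tau_xh}\,dx .
\]

\begin{lemma}\label{l:reduce}
There are constants $C,r_0>0$, numbers $\eps_j\to0$ and bounded continuous
functions $F_j$ on $\W$ such that $\epsilon F\le\epsilon F_j+\eps_j(1+\|f\|_*^2)$, and
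\begin{equation}\label{e:tangent}
\epsilon\big(\E F_j(g_\varrho+h)-\mathsf T_{\Sigma_*}(\varrho,h)\big)
\le C\,q(|\Sigma(\varrho)-\Sigma_*|)+C\|h\|_*^2+\eps_j
\end{equation}
for all $\varrho$, all $h\in\W$ and all $\Sigma_*$ with $|\Sigma_*-\Sigma_0|\le r_0$.
\end{lemma}

\begin{proof}
Choose $r_0$ so that all symmetric matrices within $2r_0$ of $\Sigma_0$ are positive
definite. The set
$\mathcal C=\{(\varrho,h):|\Sigma(\varrho)-\Sigma_0|\le2r_0,\ \|h\|_*\le1\}$ is compact.
On $\mathcal C$, the function
\[
\E F(g_\varrho+h)=\int\eta(x)\,\kr(\Sigma(\varrho),\mathrm j\tau_xh)\,dx
\]
is continuous. By Taylor's formula, it differs there from
$\mathsf T_{\Sigma_*}(\varrho,h)$ by at most
$Cq(|\Sigma(\varrho)-\Sigma_*|)+C\|h\|_*^2$. Outside $\mathcal C$, this same
expression dominates any fixed multiple of $1+|\Sigma(\varrho)|+\|h\|_*$ once $C$ is
large. In particular it dominates $|\mathsf T_{\Sigma_*}|$.

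Suppose that $\epsilon=-1$. The function $F\ge0$ is lower semicontinuous. For
$\mathsf X_1,\mathsf X_2,\mathsf X_3$ this follows from the implicit function
theorem, and for $\mathsf X_4$ from Fatou's lemma. Take bounded continuous functions
$0\le F_j\uparrow F$. By Dini's theorem, $\E F_j(g_\varrho+h)\to\E F(g_\varrho+h)$
uniformly on $\mathcal C$. This gives \eqref{e:tangent} on $\mathcal C$. Outside
$\mathcal C$ it follows from $F_j\ge0$.

Suppose that $\epsilon=+1$. We claim that
\begin{equation}\label{e:growth}
F(f)\le G_0(f):=C\big(1+\sup\nolimits_{|x|\le4}|f(x)|\big).
\end{equation}
For $\mathsf X_4$ this is clear. For $\mathsf X_3$, note that $f-u$ extends
holomorphically to a fixed complex neighborhood of $\{|x|\le2\}$, where it is
bounded by a multiple of $G_0(f)$. The mean of $f$ over the unit sphere is
$k_0f(0)$, for a constant $|k_0|<1$. Hence $\sup_{|x|\le1}|f-u|\ge cu$. The zero
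set of a real-analytic function in the unit ball has measure at most
$C(1+\log\mathsf r)$, where $\mathsf r$ is the ratio of these complex and real
suprema; this is the consequence of the formulas of Jensen and Crofton used in
\cite{DF}. It gives \eqref{e:growth}.

Take continuous functions $\tilde F_j\le G_0$ decreasing to the upper semicontinuous
envelope of $F$. Put $F_j=\min(\tilde F_j,j)$, so that $F\le F_j+G_0^2/j$. For
$(\varrho,h)\in\mathcal C$, Bulinskaya's lemma \cite[Chapter 6]{AW} shows that $u$ is
almost surely a regular value of $g_\varrho+h$. So $F$ is almost surely continuous
at $g_\varrho+h$. Dini's theorem, applied to $\E\tilde F_j(g_\varrho+h)$, gives
\eqref{e:tangent} on $\mathcal C$. Outside $\mathcal C$ it follows from
$\E G_0(g_\varrho+h)\le C(1+|\Sigma(\varrho)|+\|h\|_*)$.
\end{proof}

Let $\varphi^-(z)$ and $\varphi^+(z)$ be the infimum and the supremum of $\varphi$
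within distance $1/R$ of $z$. Both tend to $\varphi$ in $L^1$. The variable $Y_R$ lies
between the two integrals $\int\varphi^\pm(z)F(\tau_{Rz}B)\,dz$. Hence, on the event
$\{Q\le KN\}$,
\begin{equation}\label{e:compare}
tY_R\le tX_R(F_j,\varphi)+C(1+K)\eps_j+o(1).
\end{equation}
In all cases $tY_R\le C+C\sqrt{Q/N}$, by \eqref{e:growth} if $t>0$ and trivially if
$t<0$. So \eqref{e:Q} gives, for large $K$,
\begin{equation}\label{e:tail}
\E\big[e^{tNY_R};\,Q>KN\big]\le e^{(C-cK/2)N}.
\end{equation}

\subsection{Solving the variational problem}

\begin{lemma}\label{l:gap}
If $t_0$ is small, then for every line intensity $\rho$ and every $m\in\Hil$,
\[
tM_R(F_j,\varphi;\rho,m)-\I_R(\rho,m)\le\Lambda(t)-\tfrac12\I_R(\rho/\rho^t,m)+C\eps_j+o(1),
\]
where $o(1)$ does not depend on $\rho$, $m$ or $j$.
\end{lemma}

\begin{proof}
Apply \eqref{e:tangent} with $\varrho=\rho_z$, $h=\tau_{Rz}m$ and
$\Sigma_*=\Sigma(\rho_z^t)$. Multiply by $|t|\varphi(z)$ and integrate in $z$. We
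consider the resulting terms in turn.

By \eqref{e:fubini} and \eqref{e:EL}, the term linear in $\rho-\rho^t$ equals
$\frac12\int(1-1/\rho^t)(\rho-\rho^t)\,d\nu$. It cancels against the middle term of
the identity
\[
\I(\rho)=\I(\rho^t)+\tfrac12\int(1-1/\rho^t)(\rho-\rho^t)\,d\nu+\I(\rho/\rho^t).
\]

The term linear in $m$ is a finite sum of integrals
$\int\chi(z)\ip{m'}{e_{Rz}}\,dz$, where $\chi$ is a fixed bounded function supported
in $\mathcal B$ and $|m'|\le C|m|$. By \eqref{e:trace}, such an integral is at most
$C\|\chi\|_2|m|/\sqrt N$. If $\chi$ is smooth, the Helmholtz equation and two
integrations by parts gain a factor $R^{-2}$. By approximation in $L^2$, this term
is $o(1)|m|/\sqrt N$.

We may assume that $\frac12\le\rho^t\le2$, so that
$q(|\rho-\rho^t|)\le C\,\Xi(\rho/\rho^t)$. Jensen's inequality, \eqref{e:fubini} and
\eqref{e:energy} then bound the error terms by
$C|t|\,\I_R(\rho/\rho^t,m)+C\eps_j$. It remains to take $Ct_0\le\frac14$.
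\end{proof}

\begin{proof}[Proof of Theorem \ref{t:explicit}-{\bf(b)} and {\bf(c)}]
Apply Theorem \ref{t:main} to $F_j$ with $\Phi(x)=tx$, and use Lemma \ref{l:gap},
\eqref{e:compare} and \eqref{e:tail}. Taking $K$ large and then letting $j\to\infty$,
we obtain $\limsup N^{-1}\log\E e^{tNY_R}\le\Lambda(t)$.

For the reverse inequality, apply \eqref{e:gibbs} to the Gaussian law of Section
\ref{ss:lower}, with $m=0$ and $\rho$ smooth. By Lemma \ref{l:symbol}(i), the
covariance of the jet at $Rz$ tends to $\Sigma(\rho_z)$, uniformly for
$z\in\mathcal B$. The Kac--Rice formula then gives the lower bound
$t\int\varphi\,\kr(\rho_z)\,dz-\I(\rho)$. Letting $\rho\to\rho^t$ uniformly shows that
the limit is $\Lambda(t)$.

We treat $t<0$; the case $t>0$ is symmetric. Let $a=\Lambda'(t)$. By
\eqref{e:deriv}, $ta-\Lambda(t)=\I(\rho^t)$. Markov's inequality gives
$\PP(Y_R\le a)\le e^{-N\I(\rho^t)+o(N)}$. Now take $-t_0<t'<t$. Since $\Lambda$ is
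differentiable at $t'$, Markov's inequality shows that $Y_R\to\Lambda'(t')<a$ in
probability under the measure tilted by $e^{t'NY_R}$. Undoing the tilt, we get
$\PP(Y_R\le a)\ge e^{-N\I(\rho^{t'})-o(N)}$. Letting $t'\uparrow t$ shows that the
rate is $\I(\rho^t)$.

Finally, take $m=0$ in Lemma \ref{l:gap} and let $R,j\to\infty$. This gives
\[
t\int\varphi\,\kr(\rho_z)\,dz-\I(\rho)\le\Lambda(t)-\tfrac12\I(\rho/\rho^t).
\]
If $\int\varphi\,\kr(\rho_z)\,dz=a$, it follows that
$\I(\rho)\ge\I(\rho^t)+\frac12\I(\rho/\rho^t)$. So $\rho^t$ is the unique minimizer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cond}]
Let $x_*$ be the claimed limit, and fix $\eps>0$. The map
$(\varrho,h)\mapsto\E G(g_\varrho+h)$ is bounded and continuous. Suppose that
$\I_R(\rho/\rho^t,m)$ is small. Then, by \eqref{e:fubini} and \eqref{e:energy}, both
$\|\rho_z-\rho_z^t\|_{L^1(\sigma)}$ and $\|\tau_{Rz}m\|_*$ are small for all
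$z\in\mathcal B$ outside a set of small measure. Hence there is $0<\delta<1$ such that
\[
\I_R(\rho/\rho^t,m)\le2\delta\quad\Longrightarrow\quad|M_R(G,\psi;\rho,m)-x_*|\le\eps/2 .
\]
Let $\Theta:\R\to[0,1]$ be continuous, equal to $1$ within $\eps/2$ of $x_*$ and to $0$
beyond distance $\eps$. Apply Theorem \ref{t:main} to the pairs $(F_j,\varphi)$ and
$(G,\psi)$, with $\Phi(x_1,x_2)=tx_1-\Theta(x_2)$. By Lemma \ref{l:gap}, the right side
of \eqref{e:main} is at most $\Lambda(t)-\delta+C\eps_j$. Using \eqref{e:compare} and
\eqref{e:tail} as before, we get
\[
\E\big[e^{tNY_R};\,|X_R(G,\psi)-x_*|\ge\eps\big]\le e^{N(\Lambda(t)-\delta+o(1))}.
\]
On the conditioning event, $tY_R\ge ta$. So the probability that this event occurs
together with $|X_R(G,\psi)-x_*|\ge\eps$ is at most $e^{-N(\I(\rho^t)+\delta-o(1))}$.
The conditioning event itself has probability $e^{-N(\I(\rho^t)+o(1))}$.
\end{proof}

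\section{Remaining proofs}

\subsection{Proof of Proposition \ref{p:examples}}

If $\varrho$ is not singular, the vector $(g_\varrho(0),\nabla g_\varrho(0))$ is
non-degenerate. Condition on $h$, and put $f=g_\varrho+h$. Almost surely
$f(0)\notin\{0,u\}$, and by Bulinskaya's lemma $0$ is a regular value of $f$. The
indicator is continuous at such an $f$.

The function $F_L$ is bounded by the Faber--Krahn inequality. If $D(f)$ is bounded,
its diameter and volume are continuous at $f$, because its boundary is regular. If
$D(f)$ is unbounded, then $F_L$ vanishes near $f$. So $F_L$ is admissible.

Now let $d=2$. By the Faber--Krahn inequality, $O(LR)$ domains of diameter at most
$2L$ meet the circle $\{|x|=R\}$. It remains to bound the number of domains in the
disc whose diameter exceeds $L$. Each of them meets the square grid of mesh $L/2$.
Their number is thus at most the number of zeros of $B$ on $O(R/L)$ segments of
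length $2R$.

On such a segment, $\zeta\mapsto B(x_0+\zeta e)$ extends to an entire function. Its
maximum modulus $M$ on $|\zeta|\le2R$ satisfies $\E M^2\le e^{CR}$. By Jensen's
formula, the number of zeros on the segment is at most $\log_2(M/|B(x_0)|)$. This
exceeds $2K'R$ with probability at most $e^{CR}4^{-K'R}+2^{-K'R}$. Choose $K'$ large
in terms of $K$. Outside an event of probability $e^{-KR}$ there are then at most
$CK'R^2/L$ long domains, and it remains to take $L$ large. \qed

\subsection{Proof of Proposition \ref{p:taylor}}

The formula for $\Lambda''(0)$ is \eqref{e:deriv}, combined with the identity
\[
\int\Rad\varphi(x+\R\theta)\,\sigma(d\theta)=\frac2{|S^{d-1}|}\int\frac{\varphi(y)}{|x-y|^{d-1}}\,dy
\]
and with \eqref{e:fubini}. Since $\rho^t$ is a critical point, replacing it by
$1+t\dot\rho$ in the definition of $\Lambda(t)$ causes an error $O(t^4)$. Expanding
$p$, and using $\Xi(1+r)=r^2/4-r^3/6+O(r^4)$, we obtain \eqref{e:third}.

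Consider a Poisson line field whose lines $\ell$ and bounded weights $w$ have a
translation invariant intensity $\mathsf m(d\ell,dw)$. Its free energy at speed $N$ is
$\int(e^{tw\Rad\varphi(\ell)}-1)\,d\mathsf m$. A homogeneous point noise adds, in the
limit, a term linear in $t$. The third derivative at $t=0$ is thus a cubic form in
$\varphi$ whose kernel is carried by collinear triples. So is the first term of
\eqref{e:third}. By the identity above, the second term has an absolutely
continuous kernel. That kernel is non-zero when $u\neq\sqrt3$, because
$p''(1)=\frac14u(u^2-3)(2\pi)^{-1/2}e^{-u^2/2}$. Cubic forms that agree on all
non-negative $\varphi\in C_c(\R^d)$ have the same symmetric kernel. So the two free
energies differ for some $\varphi$. \qed

\subsection{Proof of Proposition \ref{p:coherent}}

The second assertion holds because $p<\frac12$. For the first, choose unit vectors
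$k_1,k_2$ with $|k_1+k_2|=1$. Put $\alpha=\ip{k_1}x$ and $\beta=\ip{k_2}x$, and
consider the wave
\[
h(x)=-\cos\alpha-\eps\cos(\alpha+\beta)-\eps\cos\beta .
\]
For fixed $\beta$, the first two terms form a sinusoid in $\alpha$ of amplitude
$|1+\eps e^{i\beta}|$. So the set $\{h>0\}$ has density
\[
\frac12-\frac1{2\pi^2}\int_0^{2\pi}\arcsin\frac{\eps\cos\beta}{|1+\eps e^{i\beta}|}\,d\beta
=\frac12+\frac{\eps^2}{2\pi}+O(\eps^3).
\]
Fix $\eps$ so that this exceeds $\frac12$. Average each plane wave in $\lambda h$ over a
cap of directions of radius $1/(\lambda R)$. The result is a vector $m\in\Hil$ with
$|m|^2\le C_\lambda N$, and it differs from $\lambda h$ by at most $C$ on $R\mathcal B$.
For large fixed $\lambda$ it follows that
\[
\liminf_RM_R(\mathbf 1_{\{f(0)>u\}},\varphi;1,m)>\tfrac12\int\varphi .
\]
The pair $(1,m)$ has bounded cost. Theorem \ref{t:main}, which holds along every
sequence, now gives the lower bound. \qed

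\begin{thebibliography}{GLPS}

\bibitem[AW]{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem[BGL]{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem[Be]{Be} M. V. Berry, Regular and irregular semiclassical wavefunctions, \emph{J. Phys. A} 10 (1977).

\bibitem[BD]{BD} W. Bryc and A. Dembo, Large deviations for quadratic functionals of Gaussian processes, \emph{J. Theoret. Probab.} 10 (1997).

\bibitem[CD]{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, \emph{Adv. Math.} 299 (2016).

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, \emph{Invent. Math.} 93 (1988).

\bibitem[DV]{DV} M. D. Donsker and S. R. S. Varadhan, Large deviations for stationary Gaussian processes, \emph{Comm. Math. Phys.} 97 (1985).

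\bibitem[EM]{EM} A. El Alaoui and A. Montanari, An information-theoretic view of stochastic localization, \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem[E1]{E1} R. Eldan, Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem[E2]{E2} R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem[GPS]{GPS} L. Gass, G. Peccati and M. Stecconi, Scars in random waves and the FGF$(\frac12)$ universality class, arXiv:2606.07842.

\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).

\bibitem[He]{He} A. Hegde, Critical point holes in smooth Gaussian fields, arXiv:2612.12353.

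\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

\bibitem[MRT]{MRT} C. Macci, M. Rossi and A. P. Todino, Moderate deviation estimates for nodal lengths of random spherical harmonics, arXiv:2006.05290.

\bibitem[MW]{MW} S. Muirhead and I. Wigman, Sign-balance of random Laplace eigenfunctions, arXiv:2604.22567.

\bibitem[NS]{NS} F. Nazarov and M. Sodin, On the number of nodal domains of random spherical harmonics, \emph{Amer. J. Math.} 131 (2009).

\bibitem[OGH]{OGH} P. O'Connor, J. Gehlen and E. J. Heller, Properties of random superpositions of plane waves, \emph{Phys. Rev. Lett.} 58 (1987).

\bibitem[Pr]{Pr} L. Priya, Concentration for nodal component count of Gaussian Laplace eigenfunctions, preprint, 2020.

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}
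\end{document}
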